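\documentclass{article}

\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_{p}}
\newcommand{\Qp}{\mathbb{Q}_{p}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Op}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cyc}{\mathrm{cyc}}
\newcommand{\ot}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\ps}[1]{\llbracket #1 \rrbracket}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
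\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\cone}{cone}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\sha}{\mathord}{mcy}{"58}

\begin{document}
\title{Cotorsionness of Selmer groups of ordinary abelian varieties over multiple $\Zp$-extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract} \footnotesize
\noindent
Let $A$ be an abelian variety over an arbitrary number field $F$, with potentially good ordinary reduction above $p$. We show that the finiteness of Tate--Shafarevich groups, a proof of which has recently been announced, forces the Selmer group of $A$ to be cotorsion over the compositum of all $\Zp$-extensions of $F(\mu_{2p^{n+1}})$ as soon as $p^n>6[F:\Q]\dim A$. It follows that the conclusions of Mazur's conjecture hold for all $\Zp$-extensions of this field outside finitely many hyperplanes. Cotorsionness also follows for every big Galois representation passing through $A$. The main ingredient is an unconditional bound for the growth of Mordell--Weil ranks over the maximal multiple $\Zp$-extension of a CM field, which does not depend on the degree of the field.

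\medskip
\noindent Keywords and Phrases: Mazur's conjecture, Selmer group, multiple $\Zp$-extension, big Galois representation, $p$-adic height.

\smallskip
\noindent Mathematics Subject Classification 2020: 11G10, 11J81, 11R23.
\end{abstract}

\section{Introduction}

The main conjecture of Iwasawa theory and the algebraic functional equation are both assertions about the characteristic ideal of a dual Selmer group. The first thing one wants to know about this module is therefore that it is torsion. For an abelian variety with good ordinary reduction above $p$, Mazur \cite{Maz} conjectured that this holds over the cyclotomic $\Zp$-extension, and that the Mordell--Weil group over this extension is finitely generated. Torsionness would then hold over every multiple $\Zp$-extension containing the cyclotomic one (see \cite{HO} for more general ascent results).

Mazur's conjecture is known in situations where automorphic methods apply, most notably for elliptic curves over $\Q$ and abelian base fields, by Kato \cite{K} and Rohrlich \cite{Roh}. For a given abelian variety, it also follows from the finiteness of the Selmer group over the base field \cite{Maz}, or from the finiteness of the Tate--Shafarevich group together with the non-degeneracy of the cyclotomic $p$-adic height \cite{Sch, PR}. The general theory has had to work around the question. The functional equations of Greenberg \cite{G89}, of Lai--Longhi--Tan--Trihan \cite{LLTT} and of Hao--Lim \cite{HL} compare a Selmer group with the Selmer group of the Tate dual without deciding whether either is cotorsion. The Diophantine applications of $\Zp^2$-extensions found by Lim \cite{Lim} assume Mazur's conjecture. To our knowledge, no cotorsion theorem over multiple $\Zp$-extensions has been available for all ordinary abelian varieties, even under the Birch and Swinnerton-Dyer conjecture.

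In this paper we prove such a theorem. Fix a prime $p$, and call an abelian variety $A$ over a number field $F$ \emph{ordinary} if it has potentially good ordinary reduction at every prime above $p$. Our only further hypothesis is the following.

\medskip
\textbf{(Sha)}: The group $\sha(A/F')[p^\infty]$ is finite for every finite extension $F'$ of $F$.
\medskip

A proof of the finiteness of Tate--Shafarevich groups has recently been announced by OpenAI; see \cite[Section 1]{Geh}, where it is quoted and applied. We have not examined that proof, and so we keep \textbf{(Sha)} as an explicit hypothesis wherever it is used.

\begin{theorem}[Theorem \ref{torsion thm}] \label{intro1}
Let $A$ be an ordinary abelian variety over a number field $F$ which satisfies \textbf{(Sha)}. Let $F'=F(\mu_{2p^{n+1}})$, where $p^n>6[F:\Q]\dim A$. Then the Selmer group of $A$ over the compositum of all $\Zp$-extensions of $F'$ is cotorsion.
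\end{theorem}

No automorphy is required, and nothing is assumed about $F$, the endomorphisms of $A$, the residual representation or $p$-adic regulators. No auxiliary prime is allowed to ramify.

Our second theorem returns to single $\Zp$-extensions. Recall that those of a given field form a projective space over $\Qp$ (see \cite{G73}).

\begin{theorem}[Theorem \ref{Zp thm}] \label{intro2}
In the setting of Theorem \ref{intro1}, for every $\Zp$-extension $F_\infty$ of $F'$ outside finitely many hyperplanes, the Selmer group of $A$ over $F_\infty$ is cotorsion and the group $A(F_\infty)$ is finitely generated.
\end{theorem}

In particular, for every $m$, both conclusions hold for uncountably many $\Zp$-extensions of $F'$ which share their first $m$ layers with the cyclotomic one. We do not prove Mazur's conjecture itself, since the cyclotomic extension might lie on one of the exceptional hyperplanes.

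Theorem \ref{intro1} propagates to families. In Theorem \ref{big thm}, we show that both Selmer groups in the functional equation of \cite{HL} are cotorsion over the same extension, for every big Galois representation having a specialization which occurs in $A$.

All of these results rest on the next theorem, which is unconditional. The meaning of ``almost all'' is given in Definition \ref{almost all}.

\begin{theorem}[Theorem \ref{bound thm}] \label{intro3}
Let $B$ be an ordinary abelian variety over a CM field $L$, and let $\wt{L}$ be the compositum of all $\Zp$-extensions of $L$. Then almost all finite order characters of $\Gal(\wt{L}/L)$ occur in $B(\wt{L})\ot\Qpb$ with multiplicity at most $6\dim B$.
\end{theorem}

Let us describe the proofs. After a Weil restriction, we are dealing with an abelian variety $B$ over a CM field $K$. Let $L$ be the $n$-th layer of the cyclotomic $\Zp$-extension of $K$, and let $r$ be the corank of the Selmer group over $\wt{L}$. The non-commutative group $\Gal(\wt{L}/K)$ is torsion-free, and this forces $p^n$ to divide $r$. On the other hand, Theorem \ref{intro3} and \textbf{(Sha)} give $r\leq 6\dim B$. Hence $r=0$ once $n$ is large. Everything thus depends on the bound in Theorem \ref{intro3} being independent of $L$.

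To obtain this bound, we observe that at almost every character, Selmer classes deform to first order in every direction. In classical language, all $p$-adic height pairings vanish there. The height attached to the cyclotomic direction involves all the $p$-adic embeddings of $L$, and gives nothing uniform in $L$. A CM field, however, also has directions which involve only two embeddings. The vanishing of the height in such a direction produces many algebraic points on an analytic subgroup of small dimension in a semiabelian variety. A transcendence theorem of Waldschmidt then supplies an obstructing algebraic subgroup, which we control by means of the N\'eron--Tate height.

Several of the ingredients are classical. The link between degenerate heights and non-torsion Iwasawa modules is due to Schneider \cite{Sch} and Perrin-Riou \cite{PR}. Section \ref{compare section} is a direct proof of the part we need of the comparison between the heights of Nekov\'a\v{r} \cite[Chapter 11]{Nek} and those of Mazur--Tate \cite{MT}. The study of $p$-adic heights by transcendence methods goes back to Bertrand \cite{Ber}, who treated CM elliptic curves. The behaviour of ranks under passage to an open subgroup is standard in non-commutative Iwasawa theory (see \cite{How}). Our contribution is the uniform bound, and the observation that it can be played against this divisibility.

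The paper is organized as follows. Section \ref{algebraic section} contains preliminaries on Iwasawa modules and on semiabelian varieties. The main results are stated in full in Section \ref{main section}. Section \ref{compare section} turns deformations of Selmer classes into relations satisfied by algebraic points. The proofs of the main results occupy Sections \ref{bound section} and \ref{torsion section}, and Section \ref{examples section} gives examples. Section \ref{appendix} recalls the proof of Waldschmidt's theorem in the form that we use.

\section{Algebraic preliminaries} \label{algebraic section}

Number fields are viewed as subfields of $\Qb$, and we fix an embedding $\Qb\subseteq\Qpb$. The logarithm on $\Qpb^\times$ is normalized by $\log p=0$. Its kernel consists of the roots of powers of $p$, and so is contained in $\Qb^\times$.

Let $G\cong\Zp^d$ with $d\geq 1$, and let $\La=\Zp\ps{G}$. By a \emph{character} of $G$ we mean a continuous homomorphism $\chi:G\lra\Qpb^\times$ of finite order. It extends to a ring homomorphism on $\La$.

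\begin{defn} \label{almost all}
A property holds for \emph{almost all} characters of $G$ if there are finitely many nontrivial elements $\gamma_i\in G$ such that it holds for every $\chi$ with $\chi(\gamma_i)\neq 1$ for all $i$.
\end{defn}

Such characters exist: compose a homomorphism $G\to\Zp$ killing no $\gamma_i$ with a character of large order. Note also that the condition $\chi(\gamma_i)\neq1$ depends only on $\ker\chi$. By a theorem of Monsky \cite[Theorem 2.6]{Mon}, a nonzero $f\in\La$ satisfies $\chi(f)\neq 0$ for almost all $\chi$.

Let $\Phi$ be a finite extension of $\Qp$ containing the values of $\chi$, and let $\la:G\lra\Op_\Phi$ be a continuous homomorphism. We write $\Phi[\eps]$ for the ring of dual numbers, and $\chi_\la:\La\lra\Op_\Phi[\eps]$ for the homomorphism given by $\gamma\mapsto\chi(\gamma)(1+\eps\la(\gamma))$.

\begin{lemma} \label{generic lemma}
\begin{enumerate}
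\item[$(a)$] For a finitely generated $\La$-module $X$, we have $\dim (X\ot_{\La,\chi}\Qpb)\geq\rank_\La X$ for every $\chi$, with equality for almost all $\chi$.
\item[$(b)$] Let $\mathcal{C}$ be a bounded complex of finitely generated projective $\La$-modules. For almost all $\chi$, the map
\[ H^1(\mathcal{C}\ot_{\La,\chi_\la}\Phi[\eps])\lra H^1(\mathcal{C}\ot_{\La,\chi}\Phi)\]
is surjective for every choice of $\Phi$ and $\la$.
\end{enumerate}
\end{lemma}

\begin{proof}
The inequality in (a) follows from Nakayama's lemma. Choose $f\neq 0$ such that $X[1/f]$ and all the $H^i(\mathcal{C})[1/f]$ are free over $\La[1/f]$. Then $\mathcal{C}[1/f]$ is homotopy equivalent to its cohomology. If $\chi(f)\neq0$, both $\chi$ and $\chi_\la$ factor through $\La[1/f]$, and the remaining assertions hold for $\chi$. We conclude by Monsky's theorem.
\end{proof}

\begin{lemma} \label{divisibility}
Suppose that $G$ is open in a pro-$p$ group $\mathcal{G}$ which is an extension of $\Zp$ by $\Zp^{d-1}$. Then $[\mathcal{G}:G]$ divides $\rank_\La X$ for every finitely generated $\Zp\ps{\mathcal{G}}$-module $X$.
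\end{lemma}

\begin{proof}
The local ring $\Zp\ps{\mathcal{G}}$ is free of rank $[\mathcal{G}:G]$ over $\La$, and in particular is Noetherian. As $\mathcal{G}$ has cohomological dimension at most $d$, this ring has finite global dimension \cite[Theorem 4.1]{Bru}. Hence $X$ has a finite resolution by free $\Zp\ps{\mathcal{G}}$-modules of finite rank. Now take the alternating sum of their $\La$-ranks.
\end{proof}

We turn to semiabelian varieties, whose group law we write multiplicatively. Let $H$ be one over $\Qb$, and let $\fa$ be a subspace of $\Lie H\ot\Qpb$. The logarithm of $H$ is defined, and is functorial, on the points $z\in H(\Qpb)$ for which $z^{p^k}\to 1$. We say that such a point \emph{lies on} $\fa$ if $\log z\in\fa$.

The following is a $p$-adic case of Waldschmidt's algebraic subgroup theorem (see \cite{W83, W11}). A proof is recalled in Section \ref{appendix}.

\begin{theorem}[Waldschmidt] \label{Waldschmidt}
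Suppose that $a=\dim\fa$ is smaller than $h=\dim H$. Let $Y$ be a finitely generated subgroup of $H(\Qb)$ whose points lie on $\fa$. Then there is a connected algebraic subgroup $H'\neq H$ such that
\[ \rank\big(Y/(Y\cap H')\big)\leq\frac{2a}{h-a}\dim (H/H').\]
\end{theorem}

We shall use it through the next proposition.

\begin{proposition} \label{semiabelian prop}
Let $\mathbb{J}$ be an extension of an abelian variety of dimension $\nu$ by $\Gm^\ell$, defined over $\Qb$. Let $\fa$ be a complement of $\Lie\Gm^\ell\ot\Qpb$ in $\Lie\mathbb{J}\ot\Qpb$, and let $Y\subseteq\mathbb{J}(\Qb)$ be a finitely generated group of rank $\ell$ whose points lie on $\fa$. Suppose that
\begin{equation}\label{subgroup condition}
\rank(Y\cap H)\leq\dim(H\cap\Gm^\ell)
\end{equation}
for every connected algebraic subgroup $H$ of $\mathbb{J}$. Then $\ell\leq 3\nu$.
\end{proposition}

\begin{proof}
Set $\phi(H)=\rank(Y\cap H)-\frac23\dim H$. Among the connected subgroups on which $\phi$ is maximal, choose $H$ of least dimension. For every connected $H'\subsetneq H$, we then have
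\[\rank\big((Y\cap H)/(Y\cap H')\big)>\tfrac23\dim(H/H').\]
Write $t=\dim(H\cap\Gm^\ell)$ and $b=\dim H-t$, so that $b\leq\nu$. The points of $Y\cap H$ lie on $\fa\cap(\Lie H\ot\Qpb)$. This space has dimension at most $b$, since it meets the Lie algebra of the torus trivially. If $t>0$, Theorem \ref{Waldschmidt} gives $\frac23<2b/t$. Thus $t\leq 3b$ in all cases. Together with (\ref{subgroup condition}), this yields
\[ \frac{\ell-2\nu}{3}=\phi(\mathbb{J})\leq\phi(H)\leq t-\frac23(b+t)=\frac{t-2b}{3}\leq\frac{b}{3}\leq\frac{\nu}{3}. \qedhere\]
\end{proof}

\section{Main results} \label{main section}

For a number field $F$, we write $F_\cyc$ for its cyclotomic $\Zp$-extension and $\wt{F}$ for the compositum of all its $\Zp$-extensions. Let $A$ be an ordinary abelian variety over $F$, with dual $A^t$. For an algebraic extension $\mathcal{F}$ of $F$, denote by $\Sel(A/\mathcal{F})$ the classical $p^\infty$-Selmer group, and by $X(A/\mathcal{F})$ its Pontryagin dual.

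Let $F_\infty/F$ be a multiple $\Zp$-extension with Galois group $G$. A character $\chi$ of $G$ cuts out a cyclic extension $F_\chi$ of $F$. Let $m(A,\chi)$ and $s(A,\chi)$ be the multiplicities of $\chi$ in
\[ A(F_\chi)\ot\Qpb\quad\mbox{and}\quad X(A/F_\chi)\ot_{\Zp}\Qpb\]
respectively. Characters with the same kernel are conjugate over $\Qp$, and so these numbers depend only on $F_\chi$. They are equal if $\sha(A/F_\chi)[p^\infty]$ is finite.

The $\Zp\ps{G}$-module $X(A/F_\infty)$ is finitely generated. Mazur's control theorem, as extended by Greenberg \cite{G03}, asserts that
\[\Sel(A/F')\lra\Sel(A/F_\infty)^{\Gal(F_\infty/F')}\]
has finite kernel and cokernel for every finite extension $F'$ of $F$ in $F_\infty$. It follows that $X(A/F_\infty)\ot_{\chi}\Qpb$ has dimension $s(A,\chi)$. Lemma \ref{generic lemma}(a) therefore gives the following.

\begin{lemma} \label{control}
We have $s(A,\chi)\geq\rank_{\Zp\ps{G}}X(A/F_\infty)$ for every $\chi$, with equality for almost all $\chi$. In particular, $X(A/F_\infty)$ is torsion if and only if $s(A,\chi)=0$ for some $\chi$. In that case, the dual Selmer group is also torsion over every larger multiple $\Zp$-extension of $F$.
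\end{lemma}

We can now state our results. The first does not require \textbf{(Sha)}.

\begin{theorem} \label{bound thm}
Let $B$ be an ordinary abelian variety over a CM field $L$. Then $m(B,\chi)\leq6\dim B$ for almost all characters $\chi$ of $\Gal(\wt{L}/L)$.
\end{theorem}

For the remaining theorems, we work in the following setting.

\medskip
\textbf{(S)}: $A$ is an ordinary abelian variety over a number field $F$ satisfying \textbf{(Sha)}, $K$ is any CM field, and $K_n$ is the subextension of $K_\cyc/K$ of degree $p^n$, where
\[ p^n>6[FK:K]\dim A.\]

Taking $K=\Q(\mu_{2p})$ gives the statements in the introduction.

\begin{theorem} \label{torsion thm}
In the setting \textbf{(S)}, let $F_\infty$ be a multiple $\Zp$-extension of $FK_n$ which contains $\wt{K_n}$, and write $G=\Gal(F_\infty/FK_n)$. Then $X(A/F_\infty)$ is a torsion $\Zp\ps{G}$-module.
\end{theorem}

\begin{theorem} \label{Zp thm}
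In the setting \textbf{(S)}, write $F'=FK_n$. There are finitely many nontrivial elements $\gamma_i$ of $\Gal(\wt{F'}/F')$ such that the following statements hold for every $\Zp$-extension $F_\infty$ of $F'$ on which no $\gamma_i$ acts trivially.
\begin{enumerate}
\item[$(a)$] $X(A/F_\infty)$ and $X(A/F_\infty F'_\cyc)$ are torsion over their respective Iwasawa algebras.
\item[$(b)$] $A(F_\infty)$ is a finitely generated group.
\end{enumerate}
\end{theorem}

Finally, we consider big Galois representations as in \cite{HL}. Let $R=\Op\ps{W_1,\dots,W_m}$, where $\Op$ is the ring of integers of a finite extension of $\Qp$. A \emph{datum} $(T,\{T_v\}_{v|p})$ consists of a finite free $R$-module $T$ with a continuous, finitely ramified action of $\Gal(\Qb/F)$, together with a $\Gal(\overline{F}_v/F_v)$-stable $R$-direct summand $T_v$ for each $v|p$. The dual datum is given by $T^*=\Hom_R(T,R(1))$ and $T_v^*=\Hom_R(T/T_v,R(1))$. Write $D=T\ot_RR^\vee$ and $D^*=T^*\ot_RR^\vee$. We denote by $X_{Gr}(D/F_\infty)$ and $X_{Gr}(D^*/F_\infty)$ the duals of their Greenberg Selmer groups (see \cite[Section 3]{HL}).

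For $v|p$, let $V_v^+\subseteq V_p(A)$ be the rational Tate module of the formal group of $A$, taken over an extension of $F_v$ where $A$ has good reduction. It is stable under $\Gal(\overline{F}_v/F_v)$. We say that the datum \emph{passes through} $A$ if there is a continuous $\Op$-algebra homomorphism $x$ from $R$ to a finite extension $\Phi$ of $\Qp$ such that $T\ot_x\Phi$ is a direct summand of $V_p(A)\ot\Phi$ as a Galois representation, and $T_v\ot_x\Phi$ is its intersection with $V_v^+\ot\Phi$ for each $v|p$.

\begin{theorem} \label{big thm}
Retain the setting of Theorem \ref{torsion thm}. For every datum which passes through $A$, the $R\ps{G}$-modules $X_{Gr}(D/F_\infty)$ and $X_{Gr}(D^*/F_\infty)$ are torsion.
\end{theorem}

\section{Comparing Selmer classes and algebraic points} \label{compare section}

In this section, $B$ is an ordinary abelian variety over a totally imaginary field $L$, and $V=V_p(B)$. Let $M$ be a finite extension of $L$. For a prime $w$ of $M$ above $p$, the subspace $V_w^+$ was defined above. For $w\nmid p$, we set $V_w^+=0$. In both cases, write $V_w^-=V/V_w^+$. We shall use the following standard facts.
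\begin{itemize}
\item $H^0(M_w,V_w^-)=0$. Indeed, an abelian variety has only finitely many torsion points over a finite field or a nonarchimedean local field of characteristic zero.
\item For $w\nmid p$, we have $H^i(M_w,V)=0$ for every $i$, by local duality and the Euler characteristic formula.
\item The Kummer class $\delta(P)$ of a point $P\in B(M_w)$ vanishes in $H^1(M_w,V_w^-)$. For $w|p$, this is because a multiple of $P$ lies in the formal group over some finite extension, and restriction to a finite extension is injective.
\end{itemize}

We begin with a local lemma, which is a form of the canonical splitting of Mazur and Tate \cite{MT}.

\begin{lemma} \label{local lemma}
Let $k=M_w$, let $J$ be an extension of $B$ by $\Gm$ over $k$, and let $W=V_p(J)$. There exist a subrepresentation $W_w^+$ of $W$ and a subgroup $J_w^+$ of $J(k)$ with the following properties.
\begin{enumerate}
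\item[$(i)$] $W_w^+$ maps isomorphically onto $V_w^+$.
\item[$(ii)$] $k^\times J_w^+$ has finite index in $J(k)$.
\item[$(iii)$] The Kummer classes of points of $J_w^+$ vanish in $H^1(k,W/W_w^+)$.
\item[$(iv)$] If $w|p$, then $J_w^+$ is the exponential of a lattice in a $k$-linear complement $\fa_w$ of $\Lie\Gm$ in $\Lie J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $J(k)/k^\times=B(k)$ is compact, (ii) holds whenever $k^\times J_w^+$ is open. If $w\nmid p$, take $W_w^+=0$, and take for $J_w^+$ a compact open subgroup of pro-order prime to $p$.

Suppose that $w|p$. Let $k'/k$ be a finite Galois extension over which $B$ has good reduction. The point of $B^t$ which classifies $J$ is integral, and so $J$ extends canonically to a semiabelian scheme over $\Op_{k'}$. Its formal group $\widehat{J}$ is an extension of $\widehat{B}$ by $\widehat{\mathbb{G}}_m$, and is therefore of multiplicative type. Moreover, $V_p(\widehat{J})$ is the preimage of $V_w^+$ in $W$.

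The functor $T_p(-)(-1)$ identifies formal groups of multiplicative type over $\Op_{k'}$ with unramified representations on $\Zp$-lattices. Now $V_w^+(-1)$ is dual to the rational Tate module of the reduction of $B^t$, and so Frobenius does not have the eigenvalue $1$ on it. Hence there is a unique decomposition
\[ V_p(\widehat{J})=\Qp(1)\oplus W_w^+\]
over $k'$, and $W_w^+=V_p(\mathcal{H})$ for a unique formal subtorus $\mathcal{H}$ of $\widehat{J}$. The map $\widehat{\mathbb{G}}_m\times\mathcal{H}\to\widehat{J}$ is an isogeny, so that $\Lie\mathcal{H}\ot k'$ is a complement of $\Lie\Gm$.

By uniqueness, $W_w^+$ is stable under $\Gal(\overline{k}/k)$, and $\Lie\mathcal{H}\ot k'$ descends to a $k$-subspace $\fa_w$. Let $J_w^+$ be the exponential of a lattice in $\fa_w$, small enough to be contained in $\mathcal{H}(\Op_{k'})$. Then $k^\times J_w^+$ is open. Finally, (iii) holds after restriction to $k'$, and hence over $k$.
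\end{proof}

It will be essential that $\fa_w$ is linear over $k$, and not merely over $\Qp$.

Let $\la:\Gal(\Qb/M)\lra\Phi$ be a continuous homomorphism. By class field theory, we also view it as a homomorphism on the id\`ele class group of $M$. For a representation $Z$ over $\Qp$, write $Z_\Phi=Z\ot\Phi$ and $Z_\la=Z\ot\Phi[\eps]$, where the Galois group acts on $\Phi[\eps]$ by $1+\eps\la$. Below, $S$ is a finite set of primes containing the infinite primes, the primes above $p$ and the bad primes of $B$. We write $G_S(M)$ for the Galois group of the maximal extension of $M$ unramified outside $S$.

\begin{defn}
A point $P\in B(M)$ \emph{deforms along} $\la$ if $\delta(P)\in H^1(G_S(M),V_\Phi)$ lifts to a class in $H^1(G_S(M),V_\la)$ which vanishes in $H^1(M_w,(V_w^-)_\la)$ for every $w|p$.

When $M/L$ is cyclic of degree $q$, we call $P$ \emph{primitive} if it is killed by the $q$-th cyclotomic polynomial evaluated at a generator of $\Gal(M/L)$.
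\end{defn}

\begin{lemma} \label{deform lemma}
Let $G=\Gal(\wt{L}/L)$. For almost all characters $\chi$ of $G$, every primitive point of $B(L_\chi)$ deforms along the restriction of every continuous homomorphism $\la:G\lra\Phi$, provided that $\Phi$ contains the values of $\chi$.
\end{lemma}

\begin{proof}
Rescaling $\la$, we may assume that it has values in $\Op_\Phi$. Let $\Gal(\Qb/L)$ act on $\La=\Zp\ps{G}$ through $G$. Let $T_v^-$ be the image of $T_p(B)$ in $V_v^-$, and consider the Selmer complex
\begin{equation}\label{Selmer complex}
\mathcal{C}=\cone\Big(R\Gamma(G_S(L),T_p(B)\ot\La)\lra\bigoplus_{v|p}R\Gamma(L_v,T_v^-\ot\La)\Big)[-1].
\end{equation}
It is perfect, and its formation commutes with base change along $\chi$ and $\chi_\la$ (see \cite[Proposition 1.6.5]{FK}). For a Galois module $Z$ of finite dimension over $\Phi$, put
\[\mathcal{S}(M,Z)=\ker\Big(H^1(G_S(M),V\ot Z)\lra\bigoplus_{w|p}H^1(M_w,V_w^-\ot Z)\Big).\]
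The groups $\mathcal{S}(L,\Phi(\psi))$ and $\mathcal{S}(L,\Phi[\eps](\psi_\la))$ are quotients of the $H^1$ of the corresponding base changes of $\mathcal{C}$. By Lemma \ref{generic lemma}(b), for almost all $\chi$, the map
\begin{equation}\label{surj}
\mathcal{S}(L,\Phi[\eps](\psi_\la))\lra\mathcal{S}(L,\Phi(\psi))
\end{equation}
is surjective for every $\psi$ having the same kernel as $\chi$.

Let $M=L_\chi$. Restriction identifies $\mathcal{S}(L,\Phi(\psi))$ with the $\psi^{-1}$-eigenspace of $\mathcal{S}(M,\Phi)$. The Kummer class of a primitive point lies in the sum of these eigenspaces. It remains to lift each of its components by (\ref{surj}), restrict the lifts to $M$, and add them up.
\end{proof}

The next proposition expresses the vanishing of the $\la$-height pairing between $P$ and the point of $B^t$ which classifies $J$.

\begin{proposition} \label{reciprocity}
Suppose that $P\in B(M)$ deforms along $\la$. Let $J$ be an extension of $B$ by $\Gm$ over $M$, and let $\wt{P}\in J(M)$ be a lift of $P$. Then there exist an integer $k\geq1$ and an id\`ele $t=(t_w)$ of $M$ such that
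\[\la(t)=0\quad\mbox{and}\quad \wt{P}^{\,k}\,t_w^{-1}\in J_w^+\ \mbox{ for every }w|p.\]
\end{proposition}

\begin{proof}
Let $W=V_p(J)$, and enlarge $S$ so that $W$ and the Kummer class $y$ of $\wt{P}$ are unramified outside $S$. Let $\wt{x}\in H^1(G_S(M),V_\la)$ be the given lift of $\delta(P)$. Set $N=W_\la/\eps\Phi(1)$. This is the fibre product of $W_\Phi$ and $V_\la$ over $V_\Phi$, and we have exact sequences
\begin{gather}
0\lra N\lra W_\Phi\oplus V_\la\lra V_\Phi\lra 0, \label{seq1}\\
0\lra \Phi(1)\lra N\lra V_\la\lra 0, \label{seq2}\\
0\lra \Phi(1)\stackrel{\eps}{\lra} W_\la\lra N\lra 0. \label{seq3}
\end{gather}
Both $y$ and $\wt{x}$ map to $\delta(P)$. By (\ref{seq1}), there is a class $\xi\in H^1(G_S(M),N)$ with images $y$ and $\wt{x}$. Let $\partial$ be the connecting map of (\ref{seq3}). The local invariants of $\partial\xi\in H^2(G_S(M),\Phi(1))$ at the finite primes $w\in S$ add up to zero, and we now compute them.

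The localization $\wt{x}_w$ comes from $H^1(M_w,(V_w^+)_\la)$. For $w|p$ this is our hypothesis, and for $w\nmid p$ it holds because $H^1(M_w,V_\la)=0$. By Lemma \ref{local lemma}(i), we may choose a class in $H^1(M_w,(W_w^+)_\la)$ which maps to $\wt{x}_w$. Let $\xi_w^+$ be its image in $H^1(M_w,N)$. As $\xi_w^+$ lifts to $W_\la$, we have $\partial\xi_w^+=0$.

By (\ref{seq2}), the difference $\xi_w-\xi_w^+$ is the image of some $u_w\in H^1(M_w,\Phi(1))$. The pullback of (\ref{seq3}) along $\Phi(1)\to N$ is the extension $\Qp(1)_\la$, whose connecting map is the cup product with $\la$. Hence $\partial\xi_w=\la\cup u_w$, and so
\begin{equation}\label{sum inv}
\sum_{w}\mathrm{inv}_w(\la\cup u_w)=0.
\end{equation}

It remains to identify $u_w$. By construction, $u_w$ and $y_w$ have the same image in $H^1(M_w,(W/W_w^+)_\Phi)$. By Lemma \ref{local lemma}(ii), there is an integer $k\geq1$ such that $\wt{P}^{\,k}\in t_wJ_w^+$ with $t_w\in M_w^\times$, for all finite $w\in S$. By Lemma \ref{local lemma}(iii), the classes $ku_w$ and $\delta(t_w)$ then have the same image in $H^1(M_w,(W/W_w^+)_\Phi)$. Since $H^0(M_w,V_w^-)=0$, it follows that $ku_w=\delta(t_w)$.

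Up to a universal sign, local class field theory gives $\mathrm{inv}_w(\la\cup\delta(t_w))=\la(t_w)$. Setting $t_w=1$ at all other primes, we obtain $\la(t)=0$ from (\ref{sum inv}).
\end{proof}

\section{Proof of Theorem \ref{bound thm}} \label{bound section}

Throughout this section, $L$ is a CM field, $G=\Gal(\wt{L}/L)$, and $B$ is an ordinary abelian variety of dimension $g$ over $L$. Fix a complex conjugation $j\in\Gal(\Qb/\Q)$. It restricts to the complex conjugation $x\mapsto\bar{x}$ of $L$, and acts on $G$ as an involution.

We first choose the direction in which to deform. Let $\tau:L\ot\Qp\to\Qpb$ be induced by $L\subseteq\Qpb$. Given an id\`ele $x$ of $L$, let $x_p$ be its component at $p$, and choose $h\geq 1$ and $\alpha\in L^\times$ such that the $h$-th power of the ideal of $x$ is $(\alpha)$. Define
\begin{equation}\label{lambda}
\la(x)=\log\tau(x_p/\bar{x}_p)-\frac1h\log(\alpha/\bar{\alpha}).
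\end{equation}
This does not depend on the choices, because $u/\bar{u}$ is a root of unity for every unit $u$ of $L$. The map $\la$ is a continuous homomorphism to a finite extension of $\Qp$, and is trivial on $L^\times$ and at infinity. It therefore factors through $G$.

Clearly $\la\neq0$ and $\la(\bar{x})=-\la(x)$. On the other hand, $j$ acts trivially on $\Gal(L_\cyc/L)$. Hence there are nontrivial elements $\gamma_+,\gamma_-\in G$ with $j\gamma_\pm j^{-1}=\gamma_\pm^{\pm1}$.

Let $L'$ be a finite extension of $L$ over which all geometric endomorphisms of $B\times jB$ are defined. The following lemma will allow us to separate the two embeddings which occur in $\la$.

\begin{lemma} \label{separation}
For almost all characters $\chi$ of $G$, there is an element of $\Gal(\Qb/L')$ which acts trivially on $j(L_\chi)$ and nontrivially on $L_\chi$.
\end{lemma}

\begin{proof}
The field $j(L_\chi)$ is cut out by the conjugate character $\chi^j$. Let $e=[L':L]$ and $\varphi=\chi^e$, and suppose that no such element exists. The image of $\Gal(\Qb/L')$ in $G$ contains $G^e$, and so $\ker\varphi^j\subseteq\ker\varphi$. Thus $\varphi=(\varphi^j)^a$ for some integer $a$. Applying $j$, we get $\varphi^j=\varphi^a$, and so $a^2\equiv1$ modulo the order of $\varphi$. This order being a prime power, we have $2a\equiv\pm2$, that is, $(\varphi^j)^2=\varphi^{\pm2}$. Evaluating at $\gamma_\mp$ gives $\chi(\gamma_\mp^{4e})=1$.
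\end{proof}

From now on, fix a character $\chi$ for which the conclusions of Lemmas \ref{deform lemma} and \ref{separation} hold. Write $M=L_\chi$, $C=\Gal(M/L)$ and $f=[\Q(\chi):\Q]$. Let $U\subseteq B(M)\ot\Q$ and $U'\subseteq B^t(M)\ot\Q$ be the subspaces spanned by the primitive points. They are the sums of the isotypic components of the faithful characters of $C$.

We write $\langle\ ,\ \rangle$ for the absolute N\'eron--Tate pairing between an abelian variety and its dual. It is non-degenerate on $(B(M)\ot\mathbb{R})\times (B^t(M)\ot\mathbb{R})$ and is $C$-invariant. It therefore puts $U\ot\mathbb{R}$ and $U'\ot\mathbb{R}$ in duality. Both spaces have dimension
\[\ell=f\cdot m(B,\chi),\]
and our task is to show that $\ell\leq 6gf$.

Let $\Sigma=C\sqcup jC$, viewed as a set of embeddings of $M$ into $\Qb$. Put $e_\sigma=1$ for $\sigma\in C$, and $e_\sigma=-1$ for $\sigma\in jC$. Each $\sigma$ determines a prime $w(\sigma)$ of $M$ above $p$, and extends to an embedding of $M_{w(\sigma)}$ into $\Qpb$. Set
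\[\mathbb{B}=\prod_{\sigma\in\Sigma}\sigma B,\qquad \iota(P)=(\sigma P)_\sigma\in\mathbb{B}(\Qb),\qquad \iota'(Q)=(e_\sigma\,\sigma Q)_\sigma\in\mathbb{B}^t(\Qb)\]
for $P\in B(M)$ and $Q\in B^t(M)$.

Let $c$ be a generator of $C$. On primitive points, every element of $C$ acts as a fixed $\Z$-linear combination of $1,c,\dots,c^{f-1}$. Hence $\iota$ maps all primitive points into an abelian subvariety $\mathbb{B}_0\cong B^f\times(jB)^f$ of $\mathbb{B}$, of dimension $2gf$.

Choose points $Q_1,\dots,Q_\ell\in B^t(M)$ forming a basis of $U'$, and let $J_i$ be the extension of $B$ by $\Gm$ classified by $Q_i$. Let $\mathbb{J}_i$ be the pushout of $\prod_\sigma\sigma J_i$ along
\[\Gm^\Sigma\lra\Gm,\qquad (t_\sigma)\mapsto\prod_\sigma t_\sigma^{e_\sigma}.\]
This is the extension of $\mathbb{B}$ by $\Gm$ classified by $\iota'(Q_i)$.

Apply Lemma \ref{local lemma} to $J_i$ at $w(\sigma)$. Since $\fa_{w(\sigma)}$ is linear over $M_{w(\sigma)}$, we may extend scalars along $\sigma$ to obtain a complement of $\Lie\Gm$ in $\Lie(\sigma J_i)\ot\Qpb$. Let $\fa_i\subseteq\Lie\mathbb{J}_i\ot\Qpb$ be the image of the direct sum of these complements. It maps isomorphically onto $\Lie\mathbb{B}\ot\Qpb$.

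\begin{lemma} \label{algebraic lift}
For every primitive point $P\in B(M)$ and every $i$, some positive multiple of $\iota(P)$ lifts to a point of $\mathbb{J}_i(\Qb)$ which lies on $\fa_i$.
\end{lemma}

\begin{proof}
By Hilbert's Theorem 90, $P$ lifts to a point $\wt{P}\in J_i(M)$. By Lemma \ref{deform lemma}, $P$ deforms along the restriction of $\la$, which corresponds to $\la\circ N_{M/L}$ on id\`eles. Let $k$ and $t$ be as in Proposition \ref{reciprocity}, and put
\[\theta=\prod_{\sigma\in\Sigma}\sigma(t_{w(\sigma)})^{e_\sigma}\in\Qpb^\times.\]
By (\ref{lambda}), the equality $\la(N_{M/L}t)=0$ reads $h\log\theta=\log(\alpha/\bar{\alpha})$ for some $h\geq1$ and $\alpha\in L^\times$. As the kernel of the logarithm consists of algebraic numbers, $\theta$ is algebraic.

Let $z\in\mathbb{J}_i(\Qb)$ be the image of $(\sigma\wt{P}^{\,k})_\sigma$. Then $z\theta^{-1}$ is an algebraic point above $k\iota(P)$. It is also the image of $\big(\sigma(\wt{P}^{\,k}t_{w(\sigma)}^{-1})\big)_\sigma$, and so it lies on $\fa_i$ by Lemma \ref{local lemma}(iv).
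\end{proof}

\begin{proof}[Proof of Theorem \ref{bound thm}]
Let $\mathbb{J}$ be the restriction to $\mathbb{B}_0$ of the fibre product of $\mathbb{J}_1,\dots,\mathbb{J}_\ell$ over $\mathbb{B}$. It is an extension of $\mathbb{B}_0$ by $\Gm^\ell$. The vectors of $\Lie\mathbb{J}\ot\Qpb$ whose $i$-th component lies in $\fa_i$ for every $i$ form a complement $\fa$ of the Lie algebra of the torus.

By Lemma \ref{algebraic lift}, there are primitive points $P_1,\dots,P_\ell$ forming a basis of $U$ such that each $\iota(P_k)$ lifts to a point of $\mathbb{J}(\Qb)$ lying on $\fa$. These lifts generate a free group $Y$ of rank $\ell$. If we can verify (\ref{subgroup condition}), then Proposition \ref{semiabelian prop} gives
\[ f\cdot m(B,\chi)=\ell\leq3\dim\mathbb{B}_0=6gf,\]
which is the assertion of the theorem.

So let $H$ be a connected algebraic subgroup of $\mathbb{J}$, let $\mathbb{B}_H$ be its image in $\mathbb{B}$, and put $t=\dim(H\cap\Gm^\ell)$. The characters $(a_1,\dots,a_\ell)\in\Z^\ell$ of $\Gm^\ell$ which are trivial on $H\cap\Gm^\ell$ form a group of rank $\ell-t$. The corresponding points $Q=\sum a_iQ_i$ span a subspace $U_H'\subseteq U'$ of dimension $\ell-t$. For such a character, the pushout of $\mathbb{J}$ is split over $\mathbb{B}_H$ by the image of $H$. In other words, $\iota'(Q)$ maps to zero in $\mathbb{B}_H^t$. By functoriality of the N\'eron--Tate pairing, we obtain
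\begin{equation}\label{orthogonal}
\langle z,\iota'(Q)\rangle=0\quad\mbox{for every }z\in\mathbb{B}_H(\Qb).
\end{equation}

Next, the elements of $Y\cap H$ lie above points $\iota(P)\in\mathbb{B}_H(\Qb)$, and these points $P$ span a subspace $U_H\subseteq U$ of dimension $\rank(Y\cap H)$. Every abelian subvariety of $\mathbb{B}=(B\times jB)^{|C|}$ is the image of an endomorphism, and so $\mathbb{B}_H$ is defined over $L'$. Let $\rho\in\Gal(\Qb/L')$ be as in Lemma \ref{separation}, and let $c_1\neq1$ be its image in $C$.

For $P$ as above, the point $z=\rho\,\iota(P)-\iota(P)$ belongs to $\mathbb{B}_H(\Qb)$. Its coordinate at $\sigma$ is $\sigma(c_1-1)P$ if $\sigma\in C$, and is zero if $\sigma\in jC$. Therefore, (\ref{orthogonal}) becomes
\[0=\sum_{\sigma\in C}\langle\sigma(c_1-1)P,\sigma Q\rangle=|C|\,\langle(c_1-1)P,Q\rangle.\]
Thus $(c_1-1)U_H$ is orthogonal to $U_H'$. Only faithful characters of $C$ occur in $U$, and so $c_1-1$ is injective on $U$. By non-degeneracy, we conclude that
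\[\rank(Y\cap H)=\dim U_H\leq\ell-\dim U_H'=t.\]
This is (\ref{subgroup condition}), and the proof is complete.
\end{proof}

\section{Proof of Theorems \ref{torsion thm}, \ref{Zp thm} and \ref{big thm}} \label{torsion section}

We first record what the argument gives without \textbf{(Sha)}.

\begin{proposition} \label{dichotomy}
Let $B$ be an ordinary abelian variety over a CM field $K$, let $L=K_n$, and let $r$ be the rank of $X(B/\wt{L})$ over $\Zp\ps{\Gal(\wt{L}/L)}$. Then either $r=0$, or
\[ s(B,\chi)-m(B,\chi)\geq p^n-6\dim B\]
for almost all characters $\chi$ of $\Gal(\wt{L}/L)$.
\end{proposition}

\begin{proof}
Since $L/K$ is Galois, so is $\wt{L}/K$. Its Galois group $\mathcal{G}$ contains $G=\Gal(\wt{L}/L)\cong\Zp^d$ with index $p^n$. Moreover, $\mathcal{G}$ is an extension of $\Gal(K_\cyc/K)\cong\Zp$ by $\Gal(\wt{L}/K_\cyc)$, and the latter is a subgroup of $G$ isomorphic to $\Zp^{d-1}$. As $B$ is defined over $K$, the group $\mathcal{G}$ acts on $X(B/\wt{L})$. By Lemma \ref{divisibility}, $p^n$ divides $r$.

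If $r\neq0$, Lemma \ref{control} gives $s(B,\chi)\geq p^n$ for every $\chi$. Since $L$ is a CM field, the proposition now follows from Theorem \ref{bound thm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{torsion thm}]
Replacing $F$ by $FK$, we may assume that $K\subseteq F$. Let $B=\mathrm{Res}_{F/K}A$ and $L=K_n$. Geometrically, $B$ is a product of conjugates of $A$, and so it is ordinary of dimension $[F:K]\dim A$. For a finite extension $M$ of $K$, write $F\ot_KM=\prod_iM_i$ as a product of fields. Then
\begin{equation}\label{Shapiro}
\Sel(B/M)=\bigoplus_i\Sel(A/M_i)\quad\mbox{and}\quad\sha(B/M)=\bigoplus_i\sha(A/M_i).
\end{equation}
It follows from \textbf{(Sha)} that $s(B,\chi)=m(B,\chi)$ for every $\chi$. As $p^n>6\dim B$, Proposition \ref{dichotomy} shows that $X(B/\wt{L})$ is torsion.

Restriction identifies $G'=\Gal(F\wt{L}/FL)$ with an open subgroup of $\Gal(\wt{L}/L)$, and so $X(B/\wt{L})$ is also torsion over $\Zp\ps{G'}$. Passing to the limit in (\ref{Shapiro}), we see that $X(A/F\wt{L})$ is a direct summand of this $\Zp\ps{G'}$-module. This proves the theorem for $F_\infty=F\wt{L}$, and the general case follows from Lemma \ref{control}.
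\end{proof}

\begin{proof}[Proof of Theorem \ref{Zp thm}]
Write $G=\Gal(\wt{F'}/F')$. This group has rank at least two, since $F'$ is totally imaginary. We take three kinds of elements $\gamma_i$.
\begin{enumerate}
\item[$(1)$] By Theorem \ref{torsion thm} and Lemma \ref{control}, we have $s(A,\chi)=0$ for almost all $\chi$. Take the elements which appear in this assertion.
\item[$(2)$] Fix a prime $v$ of $F'$ above $p$, and take a nontrivial element of its inertia group in $G$.
\item[$(3)$] The group $G$ acts on $H^0(\wt{F'},V_p(A))\ot\Qpb$ with finitely many systems of eigenvalues $\eta:G\to\Qpb^\times$. By the Mordell--Weil theorem, each $\eta$ has infinite order, and so factors through at most one $\Zp$-extension. For each $\Zp$-extension arising in this way, take a nontrivial element of $G$ which fixes it.
\end{enumerate}
Suppose that no $\gamma_i$ acts trivially on $F_\infty$. By (1), we have $s(A,\chi)=0$ for all but finitely many characters of $\Gal(F_\infty/F')$. This proves (a), by Lemma \ref{control}. It also shows that $A(F_\infty)\ot\Q=A(F'')\ot\Q$ for some finite layer $F''$.

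By (3), we have $H^0(F_\infty,V_p(A))=0$, so that $A(F_\infty)[p^\infty]$ is finite. By (2), the residue field of $F_\infty$ at a prime above $v$ is finite. Since $A$ has potentially good reduction at $v$, the prime-to-$p$ torsion of $A(F_\infty)$ is finite as well.

Let $t$ be the order of $A(F_\infty)_{\mathrm{tor}}$. For $P\in A(F_\infty)$ and $\sigma\in\Gal(F_\infty/F'')$, the point $\sigma P-P$ is torsion. Hence multiplication by $t$ maps $A(F_\infty)$ into $A(F'')$ with finite kernel, and this proves (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{big thm}]
The subspaces $V_v^+$ of $V_p(A)$ and $V_p(A^t)$ are orthogonal complements under the Weil pairing. They are also respected by every Galois-equivariant idempotent, since $V_v^-$ is the largest potentially unramified quotient. Hence the dual datum passes through $A^t$, which is isogenous to $A$. It therefore suffices to treat $D$.

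Write $F'=FK_n$ and $\Omega=R\ps{G}$, and let $S$ also contain the primes at which $T$ ramifies. As in (\ref{Selmer complex}), form the perfect complex
\[\mathcal{C}^*=\cone\Big(R\Gamma(G_S(F'),T^*\ot_R\Omega)\lra\bigoplus_{v|p}R\Gamma(F'_v,(T^*/T_v^*)\ot_R\Omega)\Big)[-1].\]
By Theorem \ref{torsion thm}, there is a character $\chi$ of $G$ with $s(A,\chi)=0$. Enlarging $\Phi$, we obtain a homomorphism $(x,\chi):\Omega\to\Phi$. The base change of $\mathcal{C}^*$ along it is a direct summand of the analogous complex $\mathcal{C}_\chi$ for $V_p(A^t)\ot\Phi(\chi)$.

We claim that $\mathcal{C}_\chi$ is acyclic. Over a finite extension $k$ of $F'_v$ with $v|p$, the Euler characteristic formula shows that $H^1(k,V_v^+)$ has dimension $[k:\Qp]\dim A$. Its image in $H^1(k,V)$ contains the Kummer image, and hence is equal to it. In view of the facts listed at the start of Section \ref{compare section}, it follows that
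\[H^0(\mathcal{C}_\chi)=0\quad\mbox{and}\quad\dim H^1(\mathcal{C}_\chi)=s(A^t,\chi)=0.\]
By Poitou--Tate duality (see \cite[Theorem 6.3.4]{Nek}), the groups $H^3(\mathcal{C}_\chi)$ and $H^2(\mathcal{C}_\chi)$ are dual to the corresponding $H^0$ and $H^1$ for $A$ and $\chi^{-1}$, and so they vanish too. This proves the claim.

By Nakayama's lemma, $\mathcal{C}^*$ becomes acyclic after localization at the kernel of $(x,\chi)$. In particular, $H^2(\mathcal{C}^*)$ is a torsion $\Omega$-module. By duality again, the dual of Greenberg's strict Selmer group of $D$ over $F_\infty$ embeds in $H^2(\mathcal{C}^*)$, up to the involution $\gamma\mapsto\gamma^{-1}$ of $\Omega$. It is thus torsion.

Finally, the quotient of the Greenberg Selmer group by the strict one embeds in a finite sum of modules $\mathrm{Coind}_{G_v}^GZ_v$, where $v|p$ and each $Z_v$ is cofinitely generated over $R$ (see the proof of \cite[Lemma 4.2]{HL}). The decomposition groups $G_v$ are infinite, because $F_\infty$ contains $F'_\cyc$. These modules are therefore cotorsion over $\Omega$, and the theorem follows.
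\end{proof}

\section{Examples} \label{examples section}

In this section, \textbf{(Sha)} is assumed for the abelian varieties which occur.

\subsection{Elliptic curves and Jacobians}

Let $E$ be an ordinary elliptic curve over a number field $F$ of any signature, and suppose that $p>6[F:\Q]$. We may then take $K=\Q(\mu_p)$ and $n=1$. Thus the dual Selmer group of $E$ is torsion over the compositum of all $\Zp$-extensions of $F(\mu_{p^2})$, and $E$ has a finitely generated Mordell--Weil group over each of these $\Zp$-extensions outside finitely many hyperplanes.

The same holds over $\Q(\mu_{p^2})$ for the Jacobian of any curve of genus $g$ over $\Q$, at every ordinary prime $p>6g$. In each case, the algebraic functional equation of \cite{LLTT} over the compositum is an equality between nonzero ideals.

\subsection{Hida families and their products}

Let $E/\Q$ be an elliptic curve with good ordinary reduction at $p$, and let $(T_\mathcal{F},T_{\mathcal{F},p})$ be the datum of the Hida family through $E$. As in \cite[Section 7]{HL}, we suppose that these modules are free over a power series ring. We normalize them so that they specialize to the Tate modules of $E$ and of its formal group.

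Let $T'$ be any finitely ramified representation of $\Gal(\Qb/\Q)$ on a finite free module over a power series ring, and suppose that it has a specialization $\varrho$ with finite image. If $M$ is the field cut out by $\varrho$, then the datum
\[\big(T_\mathcal{F}\widehat{\ot}T',\ T_{\mathcal{F},p}\widehat{\ot}T'\big)\]
passes through a power of $\mathrm{Res}_{M/\Q}E$. Theorem \ref{big thm} therefore applies to its base change to an arbitrary number field.

This covers the Hida family itself. It also covers the Rankin--Selberg products and unbalanced triple products in which $\mathcal{F}$ is dominant and the other families have classical members of weight one. The same is true of the half-ordinary Rankin--Selberg deformations in which the unrestricted factor has a point with finite image.

\section{Appendix} \label{appendix}

For completeness, we recall how Theorem \ref{Waldschmidt} is proved, using Laurent's method of interpolation determinants.

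\begin{proof}[Proof of Theorem \ref{Waldschmidt}]
Let $\mu$ be the minimum of $\rank(Y/(Y\cap H'))/\dim(H/H')$ over all connected algebraic subgroups $H'\neq H$. We must show that $\mu\leq2a/(h-a)$. We may assume that $\mu>0$, and then $a\geq1$.

Embed $H$ in a projective space as in \cite{Ser}, with coordinates $X_i$ such that $X_0$ does not vanish at the identity. After rescaling the $X_i$ and choosing a suitable basis of $\fa$, the functions $(X_i/X_0)\circ\exp$ on $\fa$ are given on the unit polydisc by convergent power series in $a$ variables with integral coefficients. Replacing $Y$ by $Y^{p^k}$ does not change $\mu$. We may therefore assume that each point of $Y$ is the exponential of a vector whose coordinates have absolute value at most $1/p$.

Let $y_1,y_2,\dots$ be a finite set of generators of $Y$, and let $Y(S)$ be the set of products $\prod y_i^{s_i}$ with $0\leq s_i\leq S$. We use two standard results. Here and below, the constants $c_i>0$ are independent of $S$ and of the degree $D$.
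\begin{itemize}
\item The points of $Y(S)$ have logarithmic height at most $c_1S^2$ (see \cite{Ser}).
\item If a form of degree $D$ vanishes on $Y(hS)$ but not on $H$, then there is a connected algebraic subgroup $H'\neq H$ such that the image of $Y(S)$ in $H/H'$ has at most $c_2D^{\dim(H/H')}$ elements \cite[Th\'eor\`eme 2.1]{Phi}.
\end{itemize}
The image of $Y(S)$ in $H/H'$ has at least $S^{\mu\dim(H/H')}$ elements. Hence, if $S=\lceil c_3D^{1/\mu}\rceil$ with $c_3$ large, every form of degree $D$ which vanishes on $Y(hS)$ vanishes on $H$.

Let $N\asymp D^h$ be the dimension of the space of forms of degree $D$ restricted to $H$. We can then find $N$ monomials of degree at most $D$ in the $X_i/X_0$, and $N$ points of $Y(hS)$, such that the determinant $\Delta$ of the values of these monomials at these points is nonzero. All the points are defined over one number field, and the product formula gives
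\[\log|\Delta|_p\geq-c_4N(DS^2+\log N).\]

On the other hand, expand each of the $N$ functions as a power series on $\fa$. Then $\Delta$ becomes a convergent sum, with integral coefficients, of determinants formed from $N$ distinct monomials in $a$ variables. For large $N$, the degrees of such monomials add up to at least $c_5N^{1+1/a}$. Therefore
\[\log|\Delta|_p\leq-c_5N^{1+1/a}\log p.\]
Comparing the two bounds as $D\to\infty$, we find that $h/a\leq1+2/\mu$. This is the required inequality.
\end{proof}

\end{document}
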